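# What makes logit dynamics slow: the Ising relaxation time on every graph at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Logit dynamics for a finite opinion game is Glauber dynamics for a ferromagnetic Ising model. For neutral beliefs (zero field), we determine the logarithm of its relaxation time up to a factor $O(\log n)$, on every weighted graph and at every temperature. The answer is an equilibrium quantity. Apart from a single frozen vertex, the only obstruction to quasi-polynomial relaxation is a robust giant component in the random-cluster model on a subgraph. The factor $\log n$ is optimal for this quantity.

We deduce an approximate form of Peres's monotonicity conjecture on all graphs: weakening couplings or deleting vertices cannot raise the relaxation time from $\tau$ to more than $(n\tau)^{O(\log n)}$. For worst-case beliefs, we locate the passage from fast to slow convergence within a factor $2$ in the rationality level, on every network.

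## 1. Introduction

### 1.1 Setting

A *model* $G$ consists of a set $V$ of $n$ vertices and couplings $J_{uv}\ge0$. Its edge set $E(G)$ is the set of pairs with positive coupling. For a field $h\in\mathbb R^V$, let

$$\mu_{G,h}(\sigma)\propto\exp\Big(\sum_{uv}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v\Big),\qquad\sigma\in\{\pm1\}^V .$$

Under this measure, define

$$\mathcal E(f)=\sum_v\mathbb E\operatorname{Var}(f\mid\sigma_{V\setminus v}),\qquad\tau(G,h)=\sup_{f\text{ nonconstant}}\frac{\operatorname{Var}f}{\mathcal E(f)} .$$

We omit $h$ when it is zero. Glauber dynamics resamples one uniformly chosen spin per step. Its relaxation time is $t_{\rm rel}=n\,\tau(G,h)$.

In the opinion games of Ferraioli, Goldberg and Ventre [FGV], player $v$ has a belief $b_v\in[0,1]$, chooses $x_v\in\{0,1\}$, and pays $(x_v-b_v)^2+\sum_uw_{uv}(x_u-x_v)^2$. With $\sigma=2x-1$, logit dynamics at rationality level $\beta$ is exactly Glauber dynamics for

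$$J_{uv}=\beta w_{uv}/2,\qquad h_v=\beta(b_v-\tfrac12).$$

Its mixing time lies between $(t_{\rm rel}-1)\log2$ and $t_{\rm rel}\,\big(n+2+\beta(n+\sum_ew_e)\big)$; see [FGV]. So it suffices to study $\tau$.

### 1.2 Previous results

**General graphs.** In terms of the weighted cutwidth $\mathrm{CW}$, one has $t_{\rm rel}\le2n^2e^{2\beta\,\mathrm{CW}}$ ([FGV], following [BKMP, AFPPP]). In [FGV] the exponent is shown to have the right order, for neutral beliefs, when $\beta\gtrsim n\log n/\mathrm{CW}$. The authors ask what happens between $\log n/\mathrm{CW}$ and $n\log n/\mathrm{CW}$. For lattices and expanders, this range contains the phase transition.

The limit $\beta\to\infty$ is also studied in [MoSa]. At high temperature, there are sufficient conditions for fast mixing in terms of the spectral radius [Hay], the maximum degree [MS], and the susceptibility ([BD], using [DSS]). The transition is understood on particular families, including complete graphs [DLP], trees [BKMP], the square lattice [LS] and random regular graphs [DM, MS]. To my knowledge, no two-sided estimate was known for a general graph at a general temperature.

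**Other dynamics.** The random-cluster and Swendsen–Wang dynamics mix in polynomial time on all graphs ([GJ, FGW, FGZ], building on [JS]). They allow a whole cluster to change spin at once, so these results do not say when single-player updates are fast.

**Monotonicity.** Peres conjectured that $\tau(G)$ is increasing in every coupling; see [Nac, Conjecture 2] and [BKMP, §6]. This is known for cycles [Nac]. Monotonicity in the temperature is known for the complete graph [Kar]. A natural stronger statement is false [Shi]. I know of no earlier comparison of the kind in Theorem 2 for general graphs.

### 1.3 Results

Write $H\le G$ if $H$ is obtained from $G$ by deleting vertices and decreasing couplings. Write $G[S]$ for an induced model, $G-S$ for $G[V\setminus S]$, and $2G$ for $G$ with all couplings doubled.

The *random-cluster measure* of $H$ is

$$\phi_H(\omega)\propto2^{\kappa(\omega)}\prod_{e\in\omega}(e^{2J_e}-1),\qquad\omega\subseteq E(H).$$

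Here $\kappa(\omega)$ counts the components, or *clusters*, of $(V(H),\omega)$. Let $X_1\ge X_2$ be the numbers of vertices in the two largest clusters, with value $0$ if the cluster does not exist. For $|V(H)|\ge2$ and an integer $k\ge1$, put

$$\varepsilon(H,k)=\max\Big\{\phi_H(X_2\ge k),\ \max_{v\in V(H)}\phi_{H-v}(X_1<k)\Big\}.$$

A small value means that $H$ has a *robust giant*: there is almost always exactly one cluster of size at least $k$, and its existence does not rely on any one vertex.

A single vertex can also be frozen by its neighbours. This is measured by

$$c_v(G)=\log\mathbb E_{\mu_{G-v}}\cosh\Big(\sum_uJ_{uv}\sigma_u\Big)\in\Big[0,\sum_uJ_{uv}\Big].$$

The **barrier** of $G$ is

$$\mathsf B(G)=\max\Big\{\max_vc_v(G),\ \sup_{H\le G,\ k\ge1}\log\frac1{\varepsilon(H,k)}\Big\}.$$

Throughout, $n\ge2$. The constants in Theorems 1–4 are absolute, and nothing is assumed about degrees, weights or temperature.

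**Theorem 1 (characterization).** For every model $G$,

$$\mathsf B(G)-\log(10n^5)\ \le\ \log\tau(G)\ \le\ O(\log n)\,\big(\mathsf B(G)+\log n\big).$$

Thus $\tau$ is at most quasi-polynomial if and only if $\mathsf B$ is at most polylogarithmic. For fixed $a>0$, we have $\tau=\exp(n^{a+o(1)})$ if and only if $\mathsf B=n^{a+o(1)}$. Section 6 shows that the factor $\log n$ cannot be improved.

**Theorem 2 (approximate monotonicity).** If $H\le G$, then $\tau(H)\le(n\,\tau(G))^{O(\log n)}$.

In particular, quasi-polynomial relaxation passes to all subgraphs and all higher temperatures. So does any bound of the form $\exp(n^{a+o(1)})$.

**Theorem 3 (arbitrary beliefs).** For every field $h$, with any signs,

$$\log\tau(G,h)\le O(\log n)\,\big(\mathsf B(2G)+\log n\big).$$

To apply this to the question of [FGV], fix a network and a level $K\ge\log n$. Let $\beta_K$ be the infimum of those $\beta$ for which the barrier is at least $K$. The barrier is nondecreasing in $\beta$, so:

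- If $\beta>\beta_K$, neutral beliefs give $t_{\rm rel}\ge e^K/(10n^4)$.
- If $\beta<\beta_K$, neutral beliefs give $t_{\rm rel}\le e^{O(K\log n)}$.
- If $\beta<\beta_K/2$, all beliefs give $t_{\rm rel}\le e^{O(K\log n)}$.

We also obtain criteria that involve only independent percolation. Recall that the cutwidth of a weighted graph is the minimum, over vertex orderings, of the largest weight of a cut between a prefix and its complement.

**Theorem 4.**

(a) Define $\tilde\varepsilon(H,k)$ like $\varepsilon(H,k)$, but with edges open independently with probabilities $\tanh J_e$. Then $\tau(G)\ge1/(10n^5\tilde\varepsilon(H,k))$ for all $H\le G$ and all $k$.

(b) In an opinion game, keep each edge independently with probability $1-e^{-2\beta w_e}$ and give it weight $\beta w_e+\log n$. Suppose this random graph has cutwidth at most $r$ with probability at least $1/2$. Then $\log t_{\rm rel}\le O(\log n)(r+\log n)$ for all beliefs.

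**What is not proved.** These results do not separate polynomial from quasi-polynomial time, and Peres's exact conjecture remains open. I do not know whether the factor $2$ in Theorem 3 is needed. Estimating $\mathsf B$ on a given graph is an equilibrium problem that can still be hard, for example on $\mathbb Z^3$ at criticality.

### 1.4 Method

For the upper bound, consider moves that flip a cluster $C$ at rate $e^{-t|C|}$. Mark each vertex with probability $1-e^{-t}$ and freeze the clusters that contain a mark. What remains is a zero-field model on an induced subgraph. If it has no robust giant, it suffices to flip clusters $C$ for which another cluster has size at least $|C|/2$. Both clusters must be unmarked, which has probability at most $e^{-3t|C|/2}$. So $t$ can be replaced by $3t/2$. After $O(\log n)$ rounds, only single-site moves are needed.

For the lower bound, we sample the random-cluster model of $H$ inside that of $G$. We then show that the spin of the giant of $H$ is a slow observable for $G$.

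Lemma 5 is the Guo–Jerrum inequality. The marks are the usual ghost field of percolation theory, and their use resembles field dynamics and localization schemes [CFYZ, CE]. Robust giants are modelled on the tangles of Robertson and Seymour [RS]. Lemma 11 uses the classical duplicated variables [Per].

## 2. Preliminaries

We use the following standard facts [Gri, Chapters 1, 3 and 4].

**(F1) Edwards–Sokal coupling.** Sample $\omega\sim\phi_G$ and give its clusters independent uniform signs. The resulting $\sigma$ has law $\mu_G$. Given $\sigma$, edges are independent, and $uv$ is open with probability $(1-e^{-2J_{uv}})\mathbf 1_{\sigma_u=\sigma_v}$.

**(F2) Monotonicity.** The probability that $e$ is open, given the states of any set of other edges, is nondecreasing in those states and in the couplings. It lies in $[\tanh J_e,\,1-e^{-2J_e}]$. The conditional measures are positively associated. In particular, if $H\le G$, then $\phi_G$ dominates $\phi_H$, and $\phi_H(X_1\le s)\ge\phi_G(X_1\le s)$.

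**(F3) Markov property.** Condition on the clusters that meet a fixed vertex set, and on their signs. If their union is $A$, then the rest of $(\omega,\sigma)$ has the Edwards–Sokal law of $G-A$.

We also use the Efron–Stein inequality. It bounds the variance of a function of independent variables by the sum of its expected one-coordinate variances.

Put $Y=\sum_uJ_{uv}\sigma_u$. Under $\mu_G$, the spins off $v$ have density $e^{-c_v}\cosh Y$ with respect to $\mu_{G-v}$. The conditional variance of $\sigma_v$ is $\cosh^{-2}Y$, so its mean is $e^{-c_v}\mathbb E_{\mu_{G-v}}[1/\cosh Y]$. By Jensen's inequality,

$$e^{-2c_v}\le\mathbb E\operatorname{Var}(\sigma_v\mid\sigma_{V\setminus v})\le e^{-c_v}.\tag{1}$$

Testing with $f=\sigma_v$ gives

$$\tau(G)\ge e^{c_v(G)}\ge1.\tag{2}$$

By (F1), $e^{c_v}=\mathbb E_{\phi_{G-v}}\prod_C\cosh(\sum_{u\in C}J_{uv})$. The product does not decrease when clusters merge or couplings increase. By (F2), $c_v$ is therefore monotone in the model, and

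$$H\le G\quad\Longrightarrow\quad\mathsf B(H)\le\mathsf B(G).\tag{3}$$

The next lemma is due to Guo and Jerrum [GJ], using [JS, GrJa]. We include the proof because we need a constant that does not depend on the couplings. For a function $F$ of $\omega$, let

$$\Gamma F(\omega)=\max_e\big(F(\omega\cup e)-F(\omega)\big)^2 .$$

**Lemma 5.** If $H$ has at most $n$ vertices, then $\operatorname{Var}_{\phi_H}F\le n^6\,\mathbb E_{\phi_H}\Gamma F$.

*Proof.* Let $m=|E(H)|$, $x_e=\tanh J_e$ and $x(\gamma)=\prod_{e\in\gamma}x_e$. Let $\partial\gamma$ be the set of odd-degree vertices of $\gamma\subseteq E(H)$, and put $Z_A=\sum_{\partial\gamma=A}x(\gamma)$. Let $\xi$ contain each edge $e$ independently with probability $x_e$. Then

$$\sum_{\partial\gamma=A}x(\gamma)\,\mathbb P(\gamma\cup\xi=\omega)=\#\{\gamma\subseteq\omega:\partial\gamma=A\}\prod_{e\in\omega}x_e\prod_{e\notin\omega}(1-x_e)\le Z_\emptyset\,\phi_H(\omega),\tag{4}$$

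with equality for $A=\emptyset$. Indeed, the count is $0$ or $2^{|\omega|-|V(H)|+\kappa(\omega)}$, it is nonzero for $A=\emptyset$, and $2x_e/(1-x_e)=e^{2J_e}-1$. Summing over $\omega$ gives $Z_A\le Z_\emptyset$.

Sample an even subgraph $\zeta$ with probability $x(\zeta)/Z_\emptyset$, independently of $\xi$. Then $\zeta\cup\xi\sim\phi_H$. Put $\bar F(\gamma)=\mathbb E_\xi F(\gamma\cup\xi)$. Efron–Stein applied to $\xi$ gives

$$\operatorname{Var}F\le m\,\mathbb E\Gamma F+\operatorname{Var}\bar F(\zeta).$$

For even $\zeta,\zeta'$, decompose $\zeta\triangle\zeta'$ into cycles by a rule that depends only on this set. Pass from $\zeta$ to $\zeta'$ by toggling edges consecutively around the cycles. There are at most $m$ steps, and each intermediate subgraph has at most two odd vertices.

Consider a step between $\gamma$ and $\gamma\cup e$, and put $\gamma'=\gamma\triangle\zeta\triangle\zeta'$. Then $\partial\gamma'=\partial\gamma$ and $x(\gamma)x(\gamma')=x(\zeta)x(\zeta')$. The triple $(e,\gamma,\gamma')$ and the direction of the step determine $(\zeta,\zeta')$. Apply Cauchy–Schwarz along the paths, sum over $\gamma'$ using $Z_A\le Z_\emptyset$, and then use (4):

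$$\operatorname{Var}\bar F(\zeta)\le\frac m{Z_\emptyset}\sum_e\sum_{|\partial\gamma|\le2}x(\gamma)\,\mathbb E_\xi\Gamma F(\gamma\cup\xi)\le m^2\Big(1+\binom n2\Big)\mathbb E\Gamma F .$$

Since $m\le n^2/2$, the lemma follows. ∎

**Corollary 6.** If $H$ has at most $n$ vertices and $s\ge1$, then

$$\phi_H(X_1\le s)\,\phi_H(X_1\ge s)\le2n^6\,\phi_H(s/2<X_1\le s).$$

*Proof.* Take $F=\mathbf 1_{X_1>s}$. Adding an edge at most doubles $X_1$, so $\Gamma F\le\mathbf 1_{s/2<X_1\le s}$. Apply Lemma 5 and add the contribution of $X_1=s$. ∎

## 3. The lower bound

Together with (2), the following proposition proves the lower bound in Theorem 1. It also shows that $\mathsf B(G)$ is finite.

**Proposition 7.** If $H\le G$ and $\varepsilon=\varepsilon(H,k)$, then $\tau(G)\ge1/(10n^5\varepsilon)$.

*Proof.* Call $\eta\subseteq E(H)$ *good* if it has exactly one cluster of size at least $k$, and call that cluster its *giant*. By (F2), $\phi_H(\text{not good})\le2\varepsilon$. We repeatedly use one observation: if $\eta^0\subseteq\eta$ and $\eta$ is good, then every cluster of $\eta^0$ of size at least $k$ lies in the giant of $\eta$.

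**Construction.** Fix an order $e_1,\dots,e_m$ of $E(G)$. Let $P_i(\omega)$ be the $\phi_G$-probability that $e_i$ is open, given that the earlier edges agree with $\omega$. Define $Q_i(\eta)$ in the same way for $\phi_H$. By (F2), both are nondecreasing, $P_i>0$, and $Q_i(\eta)\le P_i(\omega)$ whenever $\eta\subseteq\omega$ on the earlier edges.

Sample $(\omega,\sigma)$ from the Edwards–Sokal law of $G$. Let $U_e$ be independent uniform variables in $(0,1)$. Define $\eta\subseteq\omega$ one edge at a time by

$$e_i\in\eta\quad\Longleftrightarrow\quad e_i\in\omega\ \text{ and }\ U_{e_i}\le Q_i(\eta)/P_i(\omega).\tag{5}$$

Given $\omega$ and $U$ on the earlier edges, $e_i\in\eta$ with probability $Q_i(\eta)$. Hence $\eta\sim\phi_H$.

More generally, suppose we prescribe $\eta$ on the first $j$ edges, as a subset of $\omega\cap E(H)$ that depends only on $\omega$ and $U$ on those edges. If we continue by (5), the completion has the conditional law of $\phi_H$ given the prescribed values. For fixed $\omega$ and $U$, it is nondecreasing in those values.

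Since $\eta\subseteq\omega$, the spins are constant on the clusters of $\eta$. Let $g$ be the spin of the giant if $\eta$ is good, and $0$ otherwise. Then $\mathbb Eg=0$ by symmetry, and $\mathbb Eg^2\ge1-2\varepsilon$.

**Step 1: $\sigma$ almost determines $g$.** Given $\sigma$, the pairs $(\mathbf 1_{e\in\omega},U_e)$ are independent. Resample the pair at one edge $e$, obtaining $\omega',\eta',g'$. If $e$ lies in neither $\omega$ nor $\omega'$, then $g=g'$. By exchangeability,

$$\mathbb P(g\ne g')\le2\,\mathbb P(g\ne g',\ e\in\omega).$$

Build $\eta^0$ from $(\omega,U)$ by (5), except that $e$ is forced to be closed. Then $\eta^0\subseteq\eta$. If $e\in\omega$, then also $\eta^0\subseteq\eta'$. To see this, note that $\omega'\subseteq\omega$ and that the two agree off $e$. By induction, at each edge after $e$,

$$Q_i(\eta^0)/P_i(\omega)\le Q_i(\eta')/P_i(\omega').$$

Let $v$ be an endpoint of $e$ if $e\in E(H)$, and any vertex of $H$ otherwise. By (F2), the successive conditional probabilities of $\eta^0$ are at least those of $\phi_{H-v}$ at any smaller history. So the law of $\eta^0$ dominates $\phi_{H-v}$, and $\mathbb P(X_1(\eta^0)<k)\le\varepsilon$.

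Suppose that $e\in\omega$, that $\eta$ and $\eta'$ are good, and that $X_1(\eta^0)\ge k$. Then the two giants intersect, so $g=g'$. Thus $\mathbb P(g\ne g')\le2(2\varepsilon+2\varepsilon+\varepsilon)=10\varepsilon$. Efron–Stein gives

$$\mathbb E\operatorname{Var}(g\mid\sigma)\le\tfrac12\sum_e\mathbb E(g-g')^2\le20m\varepsilon\le10n^2\varepsilon.\tag{6}$$

**Step 2: the order hardly matters.** Consider two orders that differ by swapping two consecutive edges. Use the same $(\omega,\sigma,U)$ for both, and call the outputs $\eta,g$ and $\eta',g'$.

The constructions agree before the swapped pair and follow the same monotone rule after it. So one of $\eta,\eta'$ contains the other, except on the event $I$ that their values on the pair are $10$ and $01$, in either order.

Let $p_{00},p_{01},p_{10},p_{11}$ be the $\phi_H$-probabilities of the values on the pair, given the common prefix of $\eta$ and $\eta'$. Positive association gives $p_{01}p_{10}\le p_{00}p_{11}$. Both outputs have law $\phi_H$, so

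$$\mathbb P(I\mid\text{prefix})\le2\min(p_{01},p_{10})\le2\max(p_{00},p_{11}).$$

On $I$, both edges belong to $\omega\cap E(H)$. Define $\eta^*\subseteq\omega$ on $I$ by keeping the prefix, giving the pair the likelier of the values $00$ and $11$, and continuing by (5). The last display gives $\mathbb P(I,\ \eta^*=\zeta)\le2\phi_H(\zeta)$ for every $\zeta$.

The configuration $\eta^*$ is comparable to both $\eta$ and $\eta'$. If all three are good, their giants have the same spin. Hence

$$\mathbb P(g\ne g')\le2\varepsilon+2\varepsilon+4\varepsilon=8\varepsilon.$$

Any two orders differ by at most $m^2/2\le n^4/8$ such swaps. So their values of $g$ differ with probability at most $n^4\varepsilon$.

**Step 3: no single spin matters.** Fix one order and put $f(\sigma)=\mathbb E[g\mid\sigma]$. By (6), $\operatorname{Var}f\ge1-11n^2\varepsilon$.

For $v\in V$, run the construction in an order that puts the edges at $v$ last. Delete $v$ and its edges from the output. Let $g_v$ be the spin of a largest remaining cluster, with ties broken by a fixed rule. By (F2), this cluster has size at least $k$ except with probability at most $\varepsilon$. With Step 2, this gives

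$$\mathbb P(g_v\ne g)\le(n^4+3)\varepsilon.$$

The variable $g_v$ depends only on the spins off $v$ and on $(\mathbf 1_{e\in\omega},U_e)$ for edges not at $v$. By (F1), $f_v=\mathbb E[g_v\mid\sigma]$ does not depend on $\sigma_v$. Therefore

$$\mathcal E(f)\le\sum_v\mathbb E(f-f_v)^2\le\sum_v\mathbb E(g-g_v)^2\le5n^5\varepsilon.$$

If $\varepsilon\le1/(10n^5)$, then $\operatorname{Var}f\ge1/2$, and the proposition follows. Otherwise it follows from $\tau\ge1$. ∎

## 4. The upper bound

Fix $G$ and write $\mathsf B=\mathsf B(G)$. In §§4.1–4.2, $H$ is an induced submodel of $G$ with at least two vertices, and probabilities refer to its Edwards–Sokal law.

Let $L=L(\omega)$ be a largest cluster, with ties broken by a fixed rule. Call a cluster $C$ *rivalled* if some other cluster has at least $|C|/2$ vertices. Every cluster other than $L$ is rivalled. The cluster $L$ is rivalled exactly on the event $T=\{X_2\ge X_1/2\}$. Put

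$$\alpha=\mathbb P(T),\qquad\delta=\min_v\mathbb P(v\notin L).$$

### 4.1 How often the largest cluster has a rival

**Lemma 8.** $\alpha\ge\delta e^{-2\mathsf B}/(8n^7)$.

*Proof.* Assume $\delta>0$, and put $\lambda=e^{-\mathsf B}/2$. Let $k\ge1$ be the largest integer such that $\phi_{H-u}(X_1<k)\le\lambda$ for all $u$. Since $\varepsilon(H,k)\ge e^{-\mathsf B}=2\lambda$, we have

$$\mathbb P(X_2\ge k)\ge2\lambda.\tag{7}$$

By maximality of $k$, some vertex $v$ satisfies

$$\phi_{H-v}(X_1\le k)>\lambda.\tag{8}$$

For a vertex set $C$, let $[C]$ be the event that $C$ is a cluster. On this event, let $Y_C$ be the size of the largest other cluster. By (F3), $Y_C$ is conditionally distributed as $X_1$ under $\phi_{H-C}$. If $|C|/2<Y_C\le|C|$, then $T$ occurs. So Corollary 6, applied to $H-C$, shows that

$$\phi_{H-C}(X_1\le|C|)\ge q\quad\Longrightarrow\quad\mathbb P([C],\ Y_C\ge|C|)\le\frac{2n^6}q\,\mathbb P([C]\cap T).\tag{9}$$

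First take $C\ni v$ with $|C|\ge k$. By (8) and (F2), we may use $q=\lambda$. Write $C_v$ for the cluster of $v$. Summing (9) over these sets gives

$$\mathbb P(v\notin L,\ |C_v|\ge k)\le2n^6\alpha/\lambda.$$

If the right side is at least $\delta/2$, the lemma follows. Otherwise $\mathbb P(|C_v|<k)\ge\delta/2$. Conditioning on $C_v$ and using (8), (F2) and (F3), we get

$$\mathbb P(X_1\le k)\ge\lambda\delta/2.$$

By (F2), we may now use $q=\lambda\delta/2$ in (9) for every $C$ with $|C|\ge k$. If $X_2\ge k$, some such $C$ is a cluster with $Y_C\ge|C|$. A configuration has at most $n$ clusters, so summing (9) and using (7) gives

$$2\lambda\le\frac{4n^6}{\lambda\delta}\,n\alpha .$$

This is the claimed bound. ∎

### 4.2 Flipping rivalled clusters suffices

For a function $f$ of the spins, let $f^C$ be its value after flipping the spins in $C$. Define

$$M(\omega)=\sum_{C\text{ rivalled}}\mathbb E\big[(f-f^C)^2\mid\omega\big],\qquad\mathcal M_H(f)=\mathbb EM .$$

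**Lemma 9.** With $A_0=4000\,n^{13}e^{4\mathsf B}$,

$$\operatorname{Var}_Hf\le A_0\big(\mathcal M_H(f)+\mathcal E_H(f)\big).$$

This also holds trivially when $H$ has at most one vertex.

*Proof.* Let $\sigma_L$ be the spin of $L$. We first approximate $f$ by a function of $\sigma_L$.

For $s=\pm1$, put $F^s(\omega)=\mathbb E[f\mid\omega,\sigma_L=s]$. Efron–Stein applied to the cluster signs gives

$$\mathbb E\big[(f-F^{\sigma_L})^2\mid\omega\big]\le M(\omega)/4\quad\text{for all }\omega,\tag{10}$$

$$\operatorname{Var}(f\mid\omega)\le M(\omega)/4\quad\text{for }\omega\in T.\tag{11}$$

We claim that $\Gamma F^s\le4M$. Fix $\omega$ and an edge $e$. Let $\mathcal A$ be the event that the endpoints of $e$ have equal spins and that the set $L(\omega\cup e)$ has spin $s$. Then

$$F^s(\omega\cup e)=\mathbb E[f\mid\omega,\mathcal A],\qquad\mathbb P(\mathcal A\mid\omega)\ge1/4 .$$

- If $\omega\notin T$, two clusters other than $L$ have total size less than $|L|$. So $L(\omega)\subseteq L(\omega\cup e)$, and $\mathcal A$ implies $\sigma_L=s$. By (10), $(F^s(\omega\cup e)-F^s(\omega))^2\le M(\omega)$.
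- If $\omega\in T$, then by (11) both $F^s(\omega\cup e)$ and $F^s(\omega)$ are within $\sqrt{M(\omega)}$ of $\mathbb E[f\mid\omega]$.

This proves the claim. Lemma 5 now gives $\operatorname{Var}F^s\le4n^6\mathcal M_H(f)$. Define constants $a_0,a$ by $a_0+as=\mathbb EF^s$. Using (10) again,

$$f=a_0+a\sigma_L+\rho,\qquad\mathbb E\rho^2\le R:=5n^6\mathcal M_H(f).\tag{12}$$

It remains to bound $a$.

**Case 1: $\delta>e^{-2\mathsf B}/16$.** Flipping $L$ preserves the law of $(\omega,\sigma)$, and $2a\sigma_L=(f-f^L)-\rho+\rho^L$. Square this and integrate over $T$, where $L$ is rivalled:

$$4a^2\alpha\le3\big(\mathcal M_H(f)+2R\big)\le9R .$$

By Lemma 8, $\alpha\ge e^{-4\mathsf B}/(128n^7)$. Hence $a^2\le384\,n^7e^{4\mathsf B}R$.

**Case 2: $\delta\le e^{-2\mathsf B}/16$.** Let $v$ attain $\delta$. Consider the seminorm

$$\|u\|_v=\big\|u-\mathbb E[u\mid\sigma_{V(H)\setminus v}]\big\|_2\le\|u\|_2 .$$

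By (1) and (3), $\|\sigma_v\|_v\ge e^{-\mathsf B}$. Apply the seminorm to $a\sigma_v=f-a_0-\rho+a(\sigma_v-\sigma_L)$ to obtain

$$|a|e^{-\mathsf B}\le\sqrt{\mathcal E_H(f)}+\sqrt R+2|a|\sqrt\delta .$$

The last term is at most half of the left side. Hence $a^2\le8e^{2\mathsf B}(\mathcal E_H(f)+R)$.

In both cases, the lemma follows from $\operatorname{Var}f\le2a^2+2R$. ∎

### 4.3 Recursion on cluster size

We now work with the Edwards–Sokal law of $G$ and a fixed function $f$ of the spins. For $t\ge0$, let

$$\mathcal D_t=\mathbb E\sum_Ce^{-t|C|}(f-f^C)^2,$$

where the sum is over all clusters. Put $A=8n^2A_0$.

**Lemma 10.** For every $t\ge0$, we have $\mathcal D_t+\mathcal E(f)\le A\,\big(\mathcal D_{3t/2}+\mathcal E(f)\big)$.

*Proof.* Mark each vertex independently with probability $1-e^{-t}$. Let $S$ be the union of the clusters that contain no mark. Let $\mathcal F$ be the $\sigma$-field generated by $S$ and the spins outside $S$. Condition first on the marks and apply (F3). This shows that, given $\mathcal F$, the configuration inside $S$ has the Edwards–Sokal law of $G[S]$.

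A cluster $C$ lies in $S$ with probability $e^{-t|C|}$. For $v\in S$, flipping $C_v$ preserves the conditional law given $\mathcal F$. Therefore

$$\mathcal D_t=\mathbb E\sum_{C\subseteq S}(f-f^C)^2\le\mathbb E\sum_{v\in S}(f-f^{C_v})^2\le4n\,\mathbb E\operatorname{Var}(f\mid\mathcal F).\tag{13}$$

Apply Lemma 9 to $G[S]$, holding the spins outside $S$ fixed in the argument of $f$. We bound the expectations of its two terms.

Further conditioning decreases expected variance, so

$$\mathbb E\,\mathcal E_{G[S]}(f)=\sum_v\mathbb E\operatorname{Var}(f\mid\mathcal F,\sigma_{V\setminus v})\le\mathcal E(f).$$

If $C$ is a rivalled cluster inside $S$, then $C$ and some other cluster $C'$ with $|C'|\ge|C|/2$ are both unmarked. Given $(\omega,\sigma)$, a union bound over $C'$ shows that this has probability at most $ne^{-3t|C|/2}$. So

$$\mathbb E\,\mathcal M_{G[S]}(f)\le n\,\mathcal D_{3t/2}.$$

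Thus $\mathcal D_t\le4nA_0\big(n\mathcal D_{3t/2}+\mathcal E(f)\big)$, which proves the lemma. ∎

**Proof of the upper bound in Theorem 1.** Let $t_i=(3/2)^i(\log A)/n$. Clusters have at most $n$ vertices, so $\mathcal D_0\le A\,\mathcal D_{t_0}$. Also $\mathcal M_G(f)\le\mathcal D_0$. Lemma 9 for $G$, followed by $j$ applications of Lemma 10, gives

$$\operatorname{Var}f\le A^{j+2}\big(\mathcal D_{t_j}+\mathcal E(f)\big).$$

Let $j$ be the least positive integer with $(3/2)^j\ge n(j+3)$, so that $j=O(\log n)$. By (13) at $t=0$,

$$\mathcal D_{t_j}\le e^{-t_j}\mathcal D_0\le4nA^{-(j+3)}\operatorname{Var}f .$$

Since $4n/A\le1/2$, this term can be absorbed on the left. We get $\tau(G)\le2A^{j+2}$. Finally, $\log A=4\mathsf B+O(\log n)$. ∎

## 5. Monotonicity and arbitrary beliefs

**Proof of Theorem 2.** A one-vertex model has $\tau=1$. Otherwise, (3) and the lower bound give

$$\mathsf B(H)\le\mathsf B(G)\le\log\big(10n^5\tau(G)\big).$$

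Now apply the upper bound to $H$. ∎

Theorem 3 follows from Theorem 1, (3) and the next lemma.

**Lemma 11.** For every $h$, we have $\tau(G,h)\le2\tau^*$, where $\tau^*=\max_{\emptyset\ne D\subseteq V}\tau(2G[D])$.

*Proof.* Let $\sigma,\sigma'$ be independent samples from $\mu_{G,h}$, and let $D$ be the set where they differ. Condition on $D$ and on the common spins outside $D$.

In the sum of the two Hamiltonians, the fields on $D$ cancel, the interactions between $D$ and its complement cancel, and the couplings inside $D$ double. Thus $\sigma_D$ has conditional law $\mu_{2G[D]}$. The function $F=f(\sigma)-f(\sigma')$ is odd in $\sigma_D$, so its conditional mean is zero. Hence

$$2\operatorname{Var}f=\mathbb EF^2\le\tau^*\sum_v\mathbb E\Big[\mathbf 1_{v\in D}\operatorname{Var}\big(F\mid\sigma_{V\setminus v},\sigma'_{V\setminus v},v\in D\big)\Big].\tag{14}$$

Fix $v$ and both configurations off $v$. Let $p,p'$ be the conditional probabilities of a plus at $v$ in the two samples. Let $d,d'$ be the changes in $f$ when that spin goes from minus to plus. The conditional value of the term for $v$ is

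$$\frac{p(1-p)\,p'(1-p')}{p(1-p')+(1-p)p'}\,(d+d')^2\le2p(1-p)\,d^2+2p'(1-p')\,d'^2 .$$

The inequality holds because the denominator is at least each of $p(1-p)$ and $p'(1-p')$. So the sum in (14) is at most $4\mathcal E(f)$. ∎

## 6. Percolation criteria and sharpness

**Proof of Theorem 4(a).** Repeat the proof of Proposition 7 with $\phi_H$ and $\phi_{H-v}$ replaced by the product measures. Now $Q_i=\tanh J^H_{e_i}$ is constant, where $J^H$ denotes the couplings of $H$. It is at most $P_i$ by (F2). The monotonicity and association properties used in that proof hold for product measures. ∎

For part (b), put $\ell_e=2J_e+2\log n$, using the couplings of $G$. Write $\ell(F)=\sum_{e\in F}\ell_e$.

**Lemma 12.** Let $H\le G$. Suppose every $\eta\in\mathcal A$ has a subset $F$ with $\ell(F)\le r$ and $\eta\setminus F\in\mathcal A'$. Then $\phi_H(\mathcal A)\le2e^r\phi_H(\mathcal A')$.

*Proof.* Deleting edges does not decrease the number of clusters. So

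$$\phi_H(\eta)\le\phi_H(\eta\setminus F)\prod_{e\in F}e^{2J_e}\le e^rn^{-2|F|}\phi_H(\eta\setminus F).$$

Sum over $\eta\setminus F$ and $F$, using $\sum_Fn^{-2|F|}\le(1+n^{-2})^{n^2/2}<2$. ∎

**Lemma 13.** If $\omega\sim\phi_G$ has $\ell$-weighted cutwidth at most $r$ with probability at least $1/2$, then $\mathsf B(G)\le2r+3$.

*Proof.* Fix $H\le G$ and $k$. By (F2), the hypothesis also holds for $\eta\sim\phi_H$. Take $\eta$ of cutwidth at most $r$, with an optimal ordering $v_1,\dots,v_s$ of $V(H)$. For $0\le i\le s$, let $F_i$ be the set of edges of $\eta$ leaving the first $i$ vertices.

We claim that deleting at most two of these cuts makes $\eta$ not good, in the sense of Section 3. Suppose otherwise. The giant of $\eta\setminus F_i$ lies on one side of cut $i$. It lies on the right for $i=0$ and on the left for $i=s$. Choose $i$ such that it is on the right for $i-1$ and on the left for $i$.

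The giant of $\eta\setminus(F_{i-1}\cup F_i)$ lies in both of these giants, so it equals $\{v_i\}$. This forces $k=1$. But then any other cluster also has size at least $k$, a contradiction.

Lemma 12 now gives $1/2\le2e^{2r}\cdot2\varepsilon(H,k)$, so $\log(1/\varepsilon(H,k))\le2r+3$.

Similarly, deleting two cuts isolates any given vertex $v$, so $1/2\le2e^{2r}\phi_G(v\text{ is isolated})$. By (F2),

$$\phi_G(v\text{ is isolated})\le\prod_u(1-\tanh J_{uv})\le e^{-\sum_uJ_{uv}}\le e^{-c_v}.$$

Hence $c_v\le2r+3$. ∎

**Proof of Theorem 4(b).** The model $2G$ has couplings $\beta w_e$. By (F2), $\phi_{2G}$ is dominated by the percolation in the statement. Lemma 13 gives $\mathsf B(2G)\le4r+3$. Apply Theorem 3. ∎

### Sharpness of Theorem 1

For a single edge, $\tau=1/(1-\tanh J)=1/\varepsilon(G,1)$. So the coefficient of $\mathsf B$ in the lower bound cannot be increased.

For the upper bound, take the complete ternary tree of depth $d=\Theta(\log n)$, with all couplings equal to some $J\ge\log n$.

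For any $H$, $k$ and $\eta$, deleting at most four edges makes $\eta$ not good. Otherwise, orient each tree edge $e$ towards the giant of $\eta\setminus e$, and take a sink $v$. Deleting the edges at $v$ leaves the giant $\{v\}$, a contradiction as before. Lemma 12 and $c_v\le4J$ now give $\mathsf B=O(J)$.

Following [BKMP], let $f$ be the recursive majority of the leaf spins, so $\operatorname{Var}f=1$. Suppose a leaf is pivotal. At each of its $d$ ancestors, the other two subtrees have opposite majorities, so some path between their leaves contains an edge with unequal spins. These $d$ paths are edge-disjoint. On a tree, edges disagree independently, each with probability at most $e^{-2J}$. Hence

$$\mathcal E(f)\le n\,(ne^{-2J})^d\le ne^{-Jd}.$$

For large $n$, this gives $\log\tau=\Omega(\log n)\,(\mathsf B+\log n)$.

### An example with an exact threshold

On graphs of maximum degree $d$ with coupling $J$, mixing takes $O(n\log n)$ steps when $(d-1)\tanh J<1$ [MS]. The next corollary shows that robust giants detect this threshold exactly.

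**Corollary 14.** Fix $d\ge3$ and $J$ with $(d-1)\tanh J>1$. On every sequence of $d$-regular graphs with edge expansion bounded away from zero and girth tending to infinity, $\tau\ge e^{\Omega(n)}$.

*Proof.* We use the sprinkling argument of [ABS]. Let $p=\tanh J$, and let $\theta>0$ be the percolation probability of the $d$-regular tree at $p$. Choose $p'<p$ whose percolation probability exceeds $0.9\theta$. Put $k=\lceil0.6\theta n\rceil$.

For a large constant $R$, let $N$ count the vertices in clusters of size at least $R$. Changing one edge changes $N$ by at most $2R$. By the girth assumption and Azuma's inequality, with probability $1-e^{-\Omega(n)}$ we have $N<1.2\theta n$ at $p$ and $N\ge0.9\theta n$ at $p'$. The first bound excludes $X_2\ge k$.

Obtain $p$-percolation by adding independent edges to $p'$-percolation. If $X_1<k$ afterwards, then the $p'$-clusters of size at least $R$ split into two families that remain disconnected, each covering at least $0.15\theta n$ vertices. There are at most $2^{n/R}$ such splits.

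By expansion and Menger's theorem, the two sides of a split are joined by $\Omega(n)$ edge-disjoint paths. At least half of them have bounded length. These constants do not depend on $R$. The added edges therefore join the two sides except with probability $e^{-cn}$, where $c>0$ does not depend on $R$. For large $R$, a union bound gives $\mathbb P(X_1<k)\le e^{-\Omega(n)}$.

Deleting a vertex multiplies this bound by at most $(1-p)^{-d}$. So $\tilde\varepsilon(G,k)\le e^{-\Omega(n)}$, and Theorem 4(a) applies. ∎
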